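# Random insertion shuffles, increasing subsequences, and the KPZ equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the total variation limit profile of the random-to-random shuffle. It equals $\frac12\mathbb E|\mathcal Z_\beta-1|$, where $\mathcal Z_\beta$ is the partition function of the continuum directed random polymer. The same formula holds uniformly over all sequences of shuffles that remove and reinsert any numbers of cards. This proves cutoff for the Reiner–Saliola–Welker shuffles. It also shows that the critical exponent in Pinsky's law of large numbers for increasing subsequences is $2/5$. The algebraic input is the eigenvector lifting of Dieker and Saliola.

## 1. Introduction

For $1\le m\le n-1$, let $\nu_m$ be the law of the following random permutation of $[n]$. Choose independent uniform $m$-subsets $A,B\subset[n]$. Map $A$ onto $B$ increasingly, and map $A^c$ onto $B^c$ by a uniform bijection.

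As a shuffle, $\nu_m$ removes $s=n-m$ random cards and reinserts them at random positions. This is the $s$-random-to-random shuffle of Reiner, Saliola and Welker [RSW]. The case $s=1$ is the random-to-random shuffle. The density of $\nu_m$ with respect to the uniform measure $U$ on $S_n$ is $Z_{n,m}/\mathbb E_UZ_{n,m}$, where $Z_{n,m}$ counts increasing subsequences of length $m$.

### 1.1 Three open problems

1. **The limit profile of random-to-random.** Subag [Su] and Bernstein and Nestoridi [BN] proved cutoff at $\frac34n\log n-\frac14n\log\log n$, with a window of order $n$. The upper bound uses the spectrum found by Dieker and Saliola [DS]. The limiting distance inside the window is known for random transpositions [Te] and star transpositions [Ne]. For random-to-random it was posed as an open question by Nestoridi [Ne, §5.2].

2. **Cutoff for general $s$.** Lafrenière [La] computed the eigenvalues recursively. Brauner, Commins, Grinberg and Saliola [BCGS] gave a closed formula, and they point out that cutoff for general $s$ has not been studied.

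3. **Pinsky's exponent.** Pinsky proved that $Z_{n,m}/\mathbb E_UZ_{n,m}\to1$ in probability if $m=o(n^{2/5})$, and that the second moment method goes no further [P1]. He then showed that this law of large numbers fails if $m/n^{4/9}\to\infty$ [P2]. This left the critical exponent, if it exists, in $[2/5,4/9]$.

To my knowledge these are the best previous results. One theorem settles all three problems.

### 1.2 Results

Let $\xi$ be white noise on $\mathcal S=(0,1)\times\mathbb R$, and let $I_k$ denote its $k$-fold Wiener–Itô integral. Let $\mathbb B$ be an independent standard Brownian bridge. Let $\rho_k((x_1,y_1),\dots,(x_k,y_k))$ be the density of $(\mathbb B(x_1),\dots,\mathbb B(x_k))$ at $(y_1,\dots,y_k)$. Define
$$
\mathcal Z_\beta=1+\sum_{k\ge1}\frac{\beta^k}{k!}I_k(\rho_k),\qquad \Psi(\beta)=\tfrac12\,\mathbb E|\mathcal Z_\beta-1| .
$$

The variable $\mathcal Z_\beta$ is the normalized point-to-point partition function of the continuum directed random polymer [AKQ]. It has the law of $\sqrt{2\pi T}\,e^{\mathcal H(T,0)}$ at $T=\beta^4$, where $\mathcal H$ is the narrow-wedge solution of the KPZ equation. This law is known explicitly through Fredholm determinants [ACQ, SS]. The function $\Psi$ is continuous, with $\Psi(0+)=0$ and $\Psi(\infty)=1$ (Lemma 5).

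A *schedule* is a sequence $\mathbf m=(m_1,\dots,m_t)$ with $t\ge1$ and $1\le m_i\le n-1$. Put $P_{\mathbf m}=\nu_{m_1}*\dots*\nu_{m_t}$ and
$$
p=\prod_{i=1}^t\frac{m_i}{n},\qquad v=\sum_{i=1}^t\Big(\frac1{m_i}-\frac1n\Big),\qquad \beta(\mathbf m)=\Big(\frac{n^2p^4}{2v}\Big)^{1/4}.
$$

**Theorem 1.**

(a) Let $n\to\infty$ along any sequence, with schedules such that $\beta(\mathbf m)\to\beta\in(0,\infty)$. Then under $U$ the density $dP_{\mathbf m}/dU$ converges in law to $\mathcal Z_\beta$, and its second moment converges to $\mathbb E\mathcal Z_\beta^2$.

(b) With the supremum taken over all schedules of all lengths,
$$
\lim_{n\to\infty}\ \sup_{\mathbf m}\ \Big|\,\|P_{\mathbf m}-U\|_{TV}-\Psi(\beta(\mathbf m))\,\Big|=0 .
$$

**Corollary 2 (limit profile).** Fix $c\in\mathbb R$. After $\lfloor\frac34n\log n-\frac14n\log\log n+cn\rfloor$ random-to-random shuffles, the total variation distance to $U$ converges to
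$$
\Psi\big((2/3)^{1/4}e^{-c}\big).
$$

**Corollary 3 (any number of cards).** Let $m=m(n)$ and $\gamma=\log(n/m)$.

(a) Suppose $\gamma=o(\log n)$, and put $t_*=\frac1{4\gamma}\log\frac{n^3\gamma}{(e^\gamma-1)\log n}$. Then
$$
\sup_{t\ge1}\Big|\,\|\nu_m^{*t}-U\|_{TV}-\Psi\big((2/3)^{1/4}e^{-\gamma(t-t_*)}\big)\Big|\to0 .
$$
In particular there is cutoff at $t_*\sim\frac{3\log n}{4\gamma}$, with window $1+1/\gamma$.

(b) If $m\le n^{1-\varepsilon}$ for a fixed $\varepsilon>0$, then boundedly many steps suffice to mix. If $t$ and $\kappa>0$ are fixed and $m\sim\kappa n^{(4t-2)/(4t+1)}$, the distance after $t$ steps converges to $\Psi(\beta)$ with $\beta^4=\kappa^{4t+1}/(2t)$.

**Corollary 4 (increasing subsequences).** If $m\sim\kappa n^{2/5}$ with $\kappa>0$, then $Z_{n,m}/\mathbb E_UZ_{n,m}$ converges in law to $\mathcal Z_\beta$ with $\beta^4=\kappa^5/2$. If $m/n^{2/5}\to\infty$, it converges to $0$ in probability. Thus the law of large numbers holds if and only if $m=o(n^{2/5})$.

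### 1.3 Method and credit

About $K=np$ cards are never removed. Their displacements follow a Brownian bridge on the scale $w=n\sqrt{2v}$. The number of other cards with displacement of order $w$ fluctuates on the scale $\sqrt w$. So $\beta=K/\sqrt w$ is the signal-to-noise ratio of a bridge planted in white noise.

The difficulty is to show that the deck carries no other information. For this we use the key idea of [DS]: the commutation relation between inserting and deleting a letter lifts eigenvectors from one deck size to the next. In §3 we encode all the eigenvalues of a joint eigenvector in one polynomial, which each lift multiplies by a linear factor. This yields an eigenvalue bound that is exact on the dominant eigenspaces. In §4 we use the bound to replace any schedule, in $L^2$, by an explicit two-step shuffle, and to show that its second moment converges to that of $\mathcal Z_\beta$. In §5 we find the planted bridge in the two-step shuffle.

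Several other ideas are borrowed:

- The recursion (3.4) is due to Lafrenière [La], and (3.5) is a generating-function form of the formula in [BCGS]. We include a short derivation.
- The $L^2$ comparison of commuting shuffles is from [Ne].
- Approximation by a measure with planted fixed points appears in [JS].
- Counting cards near their starting positions is Subag's test [Su].
- Viewing a polymer as a random shift of white noise, and identifying limits through second moments, follows [Sh, QRV].

## 2. The limit

For a bounded measurable function $g$ on $\mathcal S$, write $\mathbb B[g]=\int_0^1g(x,\mathbb B(x))\,dx$.

**Lemma 5.**

(a) $\displaystyle\mathbb E\mathcal Z_\beta^2=M(\beta):=\sum_{k\ge0}\frac{\Gamma(k/2+1)}{k!}\beta^{2k}<\infty$.

(b) For bounded $g_1,\dots,g_d\in L^2(\mathcal S)$ and bounded measurable $F$,
$$
\mathbb E\big[\mathcal Z_\beta\, F\big((\xi(g_i))_{i\le d}\big)\big]=\mathbb E\,F\big((\xi(g_i)+\beta\,\mathbb B[g_i])_{i\le d}\big).
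$$

(c) $\Psi$ is continuous, $\Psi(0+)=0$ and $\Psi(\infty)=1$.

*Proof.* (a) Let $0=x_0<x_1<\dots<x_k<x_{k+1}=1$. The covariance matrix of $(\mathbb B(x_i))_{1\le i\le k}$ has determinant $\prod_{i=0}^k(x_{i+1}-x_i)$. Hence
$$
\int\rho_k^2\,dy=(4\pi)^{-k/2}\prod_{i=0}^k(x_{i+1}-x_i)^{-1/2}.
$$
The Dirichlet integral and the duplication formula give
$$
\|\rho_k\|^2=k!\,(4\pi)^{-k/2}\frac{\pi^{(k+1)/2}}{\Gamma((k+1)/2)}=\Gamma(k/2+1).
$$
Now use orthogonality and $\mathbb EI_k(\rho_k)^2=k!\,\|\rho_k\|^2$.

(b) We have $e^{i\xi(g)}=e^{-\|g\|^2/2}\sum_k i^kI_k(g^{\otimes k})/k!$ and $\langle\rho_k,g^{\otimes k}\rangle=\mathbb E(\mathbb B[g]^k)$. Therefore
$$
\mathbb E[\mathcal Z_\beta e^{i\xi(g)}]=e^{-\|g\|^2/2}\,\mathbb Ee^{i\beta\mathbb B[g]}.
$$
Apply this to linear combinations of the $g_i$, and use uniqueness of Fourier transforms of finite signed measures.

(c) By (a), the map $\beta\mapsto\mathcal Z_\beta$ is continuous in $L^2$, and $\mathcal Z_0=1$. This gives the first two claims. Taking $F\ge0$ in (b) and approximating shows that $\mathcal Z_\beta\ge0$. So $\Psi(\beta)$ is the total variation distance between the probability measures $\mathbb P$ and $\mathcal Z_\beta\mathbb P$. Take $g(x,y)=e^{-y^2}$, so that $\mathbb B[g]>0$. By (b), $\xi(g)$ tends to $+\infty$ in probability under $\mathcal Z_\beta\mathbb P$ as $\beta\to\infty$. Hence $\Psi(\infty)=1$. ∎

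## 3. Lifting and an eigenvalue bound

### 3.1 Results used from Dieker and Saliola

Work in the vector space spanned by words over a finite alphabet with at least $n$ letters. Define three operators:

- $\mathrm{sh}_a$ sums over all ways to insert the letter $a$.
- Its adjoint $\partial_a$ sums over all ways to delete an $a$.
- $\Theta_{b,a}$ sums over all ways to replace one $b$ by $a$.

The insertions commute with one another, and the replacements commute with permutations of positions. On words of length $N$,
$$
\partial_b\,\mathrm{sh}_a=\mathrm{sh}_a\partial_b+\Theta_{b,a}+\delta_{ab}(N+1),\qquad
\Theta_{b,a}\mathrm{sh}_{b'}=\mathrm{sh}_{b'}\Theta_{b,a}+\delta_{bb'}\,\mathrm{sh}_a. \tag{3.1}
$$
The first identity is in [DS, §5.3], and the second is immediate from the definitions. Put $R_1=\sum_a\mathrm{sh}_a\partial_a$.

Let $S^\lambda$ be the Specht module, realized inside the span of the words with $\lambda_i$ copies of the $i$th letter. Put $f^\lambda=\dim S^\lambda$. The *content* of a cell is its column index minus its row index. The shape $\lambda/\mu$ is a *horizontal strip* if $\lambda_1\ge\mu_1\ge\lambda_2\ge\mu_2\ge\cdots$. We use two theorems.

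**Lifting** [DS, §5.5]. Let $\lambda^+$ be a partition obtained from $\lambda\vdash N$ by adding a cell of content $c$ in row $a$. Let $\pi$ be the isotypic projection for $\lambda^+$. Then $\mathcal L=\pi\,\mathrm{sh}_a$ maps $S^\lambda$ to $S^{\lambda^+}$, and on $S^\lambda$,
$$
R_1\mathcal L-\mathcal LR_1=(N+1+c)\mathcal L .
$$

**Decomposition** [DS, §4.3]. Let $d^\mu=\dim\ker(R_1|_{S^\mu})$. Then
$$
S^\lambda=\bigoplus_{\mu:\ \lambda/\mu\text{ a horizontal strip}}V_{\lambda/\mu},\qquad \dim V_{\lambda/\mu}=d^\mu. \tag{3.2}
$$
Here $V_{\lambda/\mu}$ is the image of $\ker(R_1|_{S^\mu})$ under successive lifts that add the cells of $\lambda/\mu$, row by row from the top.

### 3.2 Lifting all the shuffles at once

Set $R_{-1}=0$, $R_0=1$ and
$$
R_s=\frac1{s!}\sum_{a_1,\dots,a_s}\mathrm{sh}_{a_1}\cdots\mathrm{sh}_{a_s}\partial_{a_s}\cdots\partial_{a_1}.
$$
Thus $sR_s=\sum_b\mathrm{sh}_bR_{s-1}\partial_b$. On words of length $n$, the operator $R_{n-m}$ is the action of $\binom nm\frac{n!}{m!}\,\nu_m$ on positions. Being a sum of permutations of positions, each $R_s$ preserves Specht modules and commutes with $\pi$ and with every $\Theta_{b,a}$.

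Let $J_a=\sum_b\mathrm{sh}_b\Theta_{b,a}$. By (3.1), $\mathrm{sh}_bJ_a=(J_a-\mathrm{sh}_a)\mathrm{sh}_b$. We claim that on words of length $N$,
$$
R_s\,\mathrm{sh}_a=\mathrm{sh}_aR_s+\big(J_a+(N+2-s)\mathrm{sh}_a\big)R_{s-1}. \tag{3.3}
$$
This is trivial for $s=0$. For $s\ge1$, use (3.1) and then the case $s-1$ on words of length $N-1$:
$$
\begin{aligned}
sR_s\mathrm{sh}_a&=\sum_b\mathrm{sh}_bR_{s-1}\mathrm{sh}_a\partial_b+\big(J_a+(N+1)\mathrm{sh}_a\big)R_{s-1}\\
&=s\,\mathrm{sh}_aR_s+(s-1)\big(J_a+(N+1-s)\mathrm{sh}_a\big)R_{s-1}+\big(J_a+(N+1)\mathrm{sh}_a\big)R_{s-1}.
\end{aligned}
$$
Dividing by $s$ proves (3.3).

Now apply $\pi$ to (3.3). For $s=1$, the lifting theorem shows that $\pi J_a=c\mathcal L$ on $S^\lambda$. Hence on $S^\lambda$, for every $s$,
$$
R_s\mathcal L=\mathcal L\big(R_s+(N+2-s+c)R_{s-1}\big). \tag{3.4}
$$

Since $R_1=\sum_a\partial_a^*\partial_a$, a vector in $\ker R_1$ is killed by every $\partial_a$, and so by every $R_s$ with $s\ge1$. By (3.4), each $R_s$ therefore acts on $V_{\lambda/\mu}$ as a scalar $E_s$. Moreover $E_s=0$ when $s>|\lambda|-|\mu|$.

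Let $n=|\lambda|$ and $j=|\mu|$. Put $\phi_m(u)=(u-j-1)(u-j-2)\cdots(u-m)$, with $\phi_j=1$. Then
$$
(u+c)\phi_m=\phi_{m+1}+(m+1+c)\phi_m.
$$
Comparing this with (3.4) shows that a lift from length $N$ multiplies the polynomial $\sum_{m=j}^NE_{N-m}\phi_m$ by $u+c$. Thus on $V_{\lambda/\mu}$,
$$
\sum_{m=j}^nE_{n-m}\,\phi_m(u)=F(u):=\prod_{\square\in\lambda/\mu}\big(u+c(\square)\big). \tag{3.5}
$$

### 3.3 The bound

Write $\lambda=(n-k,\alpha)$ with $\alpha\vdash k$, and call $k$ the *level* of $\lambda$. Put $q=\mu_1$. We have $j\ge q$, and interlacing gives $j\ge k$. Call the strip *principal* if it lies in the first row, that is, if $\mu=(q,\alpha)$. In that case $j=q+k$.

Let $e_m(\lambda/\mu)$ be the eigenvalue of $\nu_m$ on $V_{\lambda/\mu}$. Strips with $d^\mu=0$ are ignored.

**Proposition 6.** If $m<j$, then $e_m(\lambda/\mu)=0$. If $m\ge j$, then
$$
0\le e_m(\lambda/\mu)\le\prod_{\ell=m+1}^n\Big(1-\frac k\ell\Big)\Big(1-\frac{j(j-k)}{\ell(\ell-k)}\Big),
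$$
with equality on the right for principal strips.

*Proof.* The case $m<j$ was noted above. Let $d=m-j\ge0$, and let $\Delta$ be the forward difference operator. Newton's formula applied to (3.5) gives
$$
E_{n-m}=\frac{\Delta^dF(j+1)}{d!}=\frac1{d!}\int_{[0,1]^d}F^{(d)}(j+1+x_1+\dots+x_d)\,dx .
$$
The partition $\lambda$ has at most $j+1$ rows, so every content is at least $-j$. All the factors of $F$ are therefore positive for $u\ge j+1$. Since $F^{(d)}/d!$ is an elementary symmetric function of these factors, $E_{n-m}$ is nonnegative, and increasing the contents can only increase it.

The $n-j$ contents of a horizontal strip are distinct integers, each at most $n-k-1$. So we get an upper bound by replacing them with $j-k,\dots,n-k-1$. These are exactly the contents when the strip is principal. After the replacement $F$ is a rising factorial, and
$$
\frac{\Delta^dF(j+1)}{d!}=\binom{n-j}{m-j}\prod_{\ell=m+1}^n(\ell+j-k).
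$$
Dividing by $\binom nm\frac{n!}{m!}$ gives $\prod_{\ell=m+1}^n(\ell-j)(\ell+j-k)/\ell^2$. Finally, $(\ell-j)(\ell+j-k)=\ell(\ell-k)-j(j-k)$. ∎

We draw two consequences for $k\ge1$. Both use
$$
\prod_{\ell=m+1}^n\Big(1-\frac1\ell\Big)=\frac mn,\qquad\sum_{\ell=m+1}^n\frac1{\ell(\ell-1)}=\frac1m-\frac1n.
$$
First, $1-k/\ell\le(1-1/\ell)^k$ and $j(j-k)\ge(q-k)_+^2$. So for every strip,
$$
0\le e_m(\lambda/\mu)\le\Big(\frac mn\Big)^k\exp\Big(-(q-k)_+^2\Big(\frac1m-\frac1n\Big)\Big). \tag{3.6}
$$

Second, suppose that the strip is principal and $j\le m/2$. The logarithm of the $\ell$th factor in Proposition 6 is then
$$
k\log\Big(1-\frac1\ell\Big)-\frac{j^2+O_k(j+j^4/m^2)}{\ell(\ell-1)}.
$$
Summing over $\ell$ and using $j=q+k$ gives
$$
\log e_m(\lambda/\mu)=k\log\frac mn-\Big(\frac1m-\frac1n\Big)\Big(q^2+O_k\big(j+j^4/m^2\big)\Big). \tag{3.7}
$$

## 4. Replacing a schedule by two steps

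### 4.1 Parameters

Put $x_i=n/m_i-1$. Since $1+\sum x_i\le\prod(1+x_i)\le\exp\sum x_i$, every schedule satisfies
$$
1+nv\le 1/p\le e^{nv}. \tag{4.1}
$$
If $nv$ stays bounded, then $p$ is bounded below and $\beta(\mathbf m)\to\infty$. Passing to subsequences, we obtain:
$$
\text{if }\beta(\mathbf m)\text{ is bounded as }n\to\infty,\text{ then }nv\to\infty. \tag{4.2}
$$

For the rest of §4 and in §5, assume that $\beta_n:=\beta(\mathbf m)\to\beta\in(0,\infty)$. Put $K=np$ and $w=n\sqrt{2v}$, so that $K=\beta_n\sqrt w$. By (4.2), $w\to\infty$ and $K\to\infty$. By (4.1), $v+1/n\le1/K$. Also $1/m_i\le v+1/n$ by the definition of $v$. Hence
$$
v\to0,\qquad w/n\to0,\qquad np^2=\beta_n^2\sqrt{2v}\to0,\qquad \min_i m_i\ge\frac1{2v}\ \text{ for large }n .
$$

Define
$$
m=\Big\lceil\frac1{v+1/n}\Big\rceil,\qquad r=\Big\lfloor\frac{nK}m\Big\rfloor .
$$
Then $m\ge K$, $m\sim1/v$, $m=o(n)$ and $1/m-1/n\sim v$. Also $r\le n$, $r\to\infty$, $rm/n\le K$ and $rm/n\sim K$.

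Let $T_r$ be the law of a permutation that fixes a uniform $r$-subset pointwise and permutes its complement uniformly. We compare
$$
P=P_{\mathbf m}\qquad\text{and}\qquad Q=\nu_m*T_r .
$$
Let $h$ and $\tilde h$ be their densities with respect to $U$.

### 4.2 Eigenvalues of $P$ and $Q$

For $\alpha\vdash k$ and $q\ge\alpha_1$,
$$
\binom qkf^\alpha\le f^{(q,\alpha)}\le\binom{q+k}kf^\alpha. \tag{4.3}
$$
Indeed, a standard tableau is determined by its part below the first row. Conversely, any increasing filling of that part with distinct entries from $\{k+1,\dots,q+k\}$ extends to a standard tableau.

The measure $T_r$ is an average of conjugates of the uniform measure on $S_{n-r}$, and it is central. It therefore acts on $S^\lambda$ as the scalar $\tau_\lambda=\dim(S^\lambda)^{S_{n-r}}/f^\lambda$.

The numerator counts standard tableaux with $1,\dots,n-r$ in the first row. It vanishes if $k>r$. Otherwise, by the argument for (4.3), it lies between $\binom{r-k}kf^\alpha$ and $\binom rkf^\alpha$. Consequently
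$$
\tau_\lambda\sim(r/n)^k\ \text{ for fixed }k,\qquad 0\le\tau_\lambda\le(2r/n)^k\ \text{ for all }k. \tag{4.4}
$$
The last bound is trivial if $r\ge n/2$. If $k\le r<n/2$, it follows from $\binom rk/\binom{n-k}k\le(r/(n-k))^k$.

Let $\theta_{\lambda/\mu}$ denote the eigenvalue of either $P$ or $Q$ on $V_{\lambda/\mu}$. By (3.6), (3.7) and (4.4), the following two statements hold.

**(E1)** For large $n$, all strips of all levels $k\ge1$ satisfy
$$
0\le\theta_{\lambda/\mu}\le(2p)^k e^{-v(q-k)_+^2/2}.
$$
For $P$ this holds for every $n$ and every schedule.

**(E2)** For fixed $k\ge1$ and $L>0$, uniformly over principal strips with $q\le L/\sqrt{2v}$,
$$
\theta_{\lambda/\mu}=(1+o(1))\,p^ke^{-vq^2}.
$$

To check (E2), note that $j=O(v^{-1/2})$, while $m$ and all the $m_i$ are at least $1/(2v)$. So (3.7) applies, and its error terms sum to $O(v(j+j^4v^2))=O(\sqrt v)$.

### 4.3 Second moments

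**Proposition 7.** Each of $\mathbb E_Uh^2$, $\mathbb E_Uh\tilde h$ and $\mathbb E_U\tilde h^2$ converges to $M(\beta)$. In particular $\mathbb E_U(h-\tilde h)^2\to0$.

*Proof.* The measures $\nu_1,\dots,\nu_{n-1}$ and $T_r$ are invariant under inversion. They commute, because they are simultaneously diagonal in every irreducible representation. So $P$ and $Q$ are invariant under inversion too. By Plancherel's formula and (3.2), each of the three expectations has the form
$$
1+\sum_{k\ge1}\Sigma_k,\qquad \Sigma_k=\sum_{\lambda=(n-k,\alpha)}f^\lambda\sum_\mu d^\mu\,\theta_{\lambda/\mu}\theta'_{\lambda/\mu},
$$
where both $\theta$ and $\theta'$ satisfy (E1) and (E2).

*Multiplicities.* Fix $\lambda=(n-k,\alpha)$. Let $D(x)$ be the sum of $d^\mu$ over the horizontal strips $\lambda/\mu$ with $\mu_1\le x$. For an integer $q$ with $\alpha_1\le q\le n-k$, the partitions $\mu$ counted by $D(q)$ are exactly those for which $(q,\alpha)/\mu$ is a horizontal strip. So (3.2) and (4.3) give
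$$
D(q)=f^{(q,\alpha)},\qquad D(x)\le f^\alpha\frac{(x+k)^k}{k!}\quad\text{for all }x\ge0. \tag{4.5}
$$

A non-principal strip has $\mu=(\mu_1,\alpha')$ with $|\alpha'|<k$. For each $\alpha'$, the sum of $d^\mu$ over such $\mu$ with $\mu_1\le q$ is at most $f^{(q,\alpha')}$, again by (3.2). Thus the non-principal strips contribute $O_k(q^{k-1})$ to $D(q)$.

*A summable bound.* Let $X\ge0$ be a random variable with $\mathbb P(X\ge x)=e^{-vx^2}$. The law of $\sqrt vX$ does not depend on $v$, and $\mathbb EX^k=v^{-k/2}\Gamma(k/2+1)$. Since $e^{-v(q-k)_+^2}=\mathbb P(X+k\ge q)$, (E1) gives
$$
\sum_\mu d^\mu\theta_{\lambda/\mu}\theta'_{\lambda/\mu}\le(2p)^{2k}\,\mathbb ED(X+k).
$$
Now use (4.5), the bound $f^\lambda\le n^kf^\alpha/k!$, and $\sum_{\alpha\vdash k}(f^\alpha)^2=k!$. This yields
$$
\Sigma_k\le(4np^2)^k\frac{\mathbb E(X+2k)^k}{k!}\le(8\sqrt2\,\beta_n^2)^k\frac{\Gamma(k/2+1)}{k!}+(16e\,np^2)^k. \tag{4.6}
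$$
Since $np^2\to0$, for large $n$ the right side is bounded by a fixed summable sequence. It remains to find the limit of each $\Sigma_k$.

*A fixed level.* Fix $k$, $\alpha$ and $L$. By (4.3),
$$
f^\lambda p^{2k}\sim\frac{f^\alpha}{k!}\,\beta^{2k}(2v)^{k/2}.
$$
Split the strips into three classes.

1. *Strips with $q>L/\sqrt{2v}$.* By the argument for (4.6), for large $n$ they contribute at most
$$
C_{k,\beta}\,\mathbb E\big[(\sqrt vX+1)^k;\ \sqrt vX>L/2-1\big].
$$
This does not depend on $n$ and tends to $0$ as $L\to\infty$.

2. *Non-principal strips with $q\le L/\sqrt{2v}$.* They contribute $O(v^{k/2}v^{-(k-1)/2})=o(1)$.

3. *Principal strips with $q\le L/\sqrt{2v}$.* For fixed $x>0$ we have $x/\sqrt{2v}=o(n)$. So by (4.3), (4.5) and the bound on non-principal strips,
$$
(2v)^{k/2}\sum_{\alpha_1\le q\le x/\sqrt{2v}}d^{(q,\alpha)}\longrightarrow f^\alpha\frac{x^k}{k!}.
$$
By (E2), the contribution of this class converges to
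$$
\frac{(f^\alpha)^2}{k!}\,\beta^{2k}\int_0^Le^{-x^2}\frac{x^{k-1}}{(k-1)!}\,dx .
$$

Let $L\to\infty$ and sum over $\alpha\vdash k$. We get $\Sigma_k\to\beta^{2k}\Gamma(k/2+1)/k!$. Dominated convergence completes the proof. ∎

## 5. The planted bridge

For $g\in C_c(\mathcal S)$, put $G(a,b)=g(a/n,(b-a)/w)$. For a permutation $\sigma$, define
$$
\xi_n(g)=\frac1{\sqrt w}\Big(\sum_{a=1}^nG(a,\sigma(a))-\bar G\Big),\qquad \bar G=\frac1n\sum_{a,b=1}^nG(a,b).
$$
The matrix $G$ has bounded entries. Each of its rows and columns has $O(w)$ nonzero entries.

**Proposition 8.** Under $U$, $\xi_n(g)$ converges in law to $\xi(g)$. Under $Q$, it converges in law to $\xi(g)+\beta\,\mathbb B[g]$.

We use two classical theorems.

- **Hoeffding's theorem** [Ho]. Let $\tilde G$ be an $N\times N$ matrix with zero row and column sums, and let $\sigma$ be uniform. Then $\sum_a\tilde G(a,\sigma(a))$ has variance $\frac1{N-1}\sum_{a,b}\tilde G(a,b)^2$. It is asymptotically normal if $\max\tilde G^2$ divided by this variance tends to $0$.

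- **Sampling without replacement** [Bi, Theorem 24.1]. Let $A$ be a uniform $m$-subset of $[n]$, with $m\to\infty$ and $m=o(n)$. Then the process $\mathbb B_A(x)=m^{-1/2}(|A\cap[1,nx]|-mx)$, $0\le x\le1$, converges in law to a Brownian bridge.

*Proof of Proposition 8.* We may assume $g\ne0$.

**Step 1: the noise.** Let $I,J\subset[n]$ be any deterministic sets with $|I|=|J|=N\ge n-2K$. Let $\sigma:I\to J$ be a uniform bijection. We claim that
$$
\frac1{\sqrt w}\Big(\sum_{a\in I}G(a,\sigma(a))-\bar G\Big)\Longrightarrow\mathcal N(0,\|g\|^2). \tag{5.1}
$$
The mean of the sum is $\frac1N\sum_{I\times J}G=\bar G+O(Kw/n)$, and $Kw/n=o(\sqrt w)$. Centering the rows and columns of $G|_{I\times J}$ changes each entry by $O(w/n)$. So the centered matrix $\tilde G$ has bounded entries, and a Riemann sum gives
$$
\sum_{I\times J}\tilde G^2=\sum_{I\times J}G^2+O(w^2)=nw\big(\|g\|^2+o(1)\big).
$$
Since $w\to\infty$, Hoeffding's theorem gives (5.1). The sequences $I,J$ were arbitrary, so the convergence is uniform over them. The case $I=J=[n]$ proves the first assertion.

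**Step 2: a simpler model for $Q$.** Let $A,B$ be the sets in the definition of $\nu_m$, and let $\varphi:A\to B$ be the increasing bijection. Let $S$ be the independent $r$-set in the definition of $T_r$. Given $(A,B,S)$, a sample from $Q$ is uniform on the set $\Omega$ of permutations $\sigma$ such that

(i) $\sigma=\varphi$ on $A\cap S$;

(ii) $\sigma(S\setminus A)\subset B^c$.

Let $\sigma'$ be uniform subject to (i) alone. We couple $\sigma$ and $\sigma'$ so that their values of $\xi_n(g)$ differ by $o(1)$ in $L^1$. If $r=n$, then (i) implies (ii) and we take $\sigma=\sigma'$. Otherwise put
$$
V=\{a\in S\setminus A:\sigma'(a)\in B\},\qquad Y=\{a\notin S:\sigma'(a)\notin B\}.
$$
Counting preimages of $B^c$ gives $|Y|=(n-m)-|S\setminus A|+|V|\ge|V|$. Choose a uniform injection $\iota:V\to Y$. Obtain $\sigma$ from $\sigma'$ by exchanging the values at $a$ and $\iota(a)$, for each $a\in V$.

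Then $\sigma\in\Omega$. Its conditional law is invariant under permuting the values in $B^c$ and under permuting the arguments in $S^c$. These operations act transitively on $\Omega$: the first can produce any prescribed restriction to $S\setminus A$, and the second can then produce any prescribed restriction to $S^c$. So $\sigma$ is uniform on $\Omega$.

Let $H=V\cup\iota(V)$ be the set on which $\sigma\ne\sigma'$. We have
$$
\mathbb E\big[\,|V|\ \big|\ A,B,S\big]=|S\setminus A|\,\frac{m-|A\cap S|}{n-|A\cap S|}\le\frac{rm}n\le K .
$$
We bound the contributions of $H\cap A$ and $H\setminus A$ separately.

The set $H\cap A$ lies in $S^c$. By symmetry among the arguments in $S^c$,
$$
\mathbb E|H\cap A|\le K\,\mathbb E\frac{|A\setminus S|}{n-r}=\frac{Km}n=o(K).
$$

Next condition only on $(A,B)$. The joint law of $(\sigma,\sigma')$ is then invariant under permuting the arguments in $A^c$. Hence
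$$
\mathbb E\sum_{a\in H\setminus A}|G(a,\sigma(a))|
=\mathbb E\sum_{a\in H\setminus A}\frac1{n-m}\sum_{a'\notin A}|G(a',\sigma(a))|=O(Kw/n)=o(K).
$$
The same holds with $\sigma'$ in place of $\sigma$. Since $K\asymp\sqrt w$, the coupling has the required property. It now suffices to treat $\sigma'$.

**Step 3: the signal.** List $A$ and $B$ increasingly as $(A_i)_{i\le m}$ and $(B_i)_{i\le m}$. The points of $A\cap S$ contribute
$$
W=\frac1{\sqrt w}\sum_{i=1}^m\mathbf 1_{\{A_i\in S\}}\,G(A_i,B_i)
$$
to $\xi_n(g)$. Given $(A,B)$, the variance of $W$ is $O(rm/(nw))=o(1)$. Since $rm/(n\sqrt w)\to\beta$,
$$
W=\frac\beta m\sum_{i=1}^mg\Big(\frac{A_i}n,\frac{B_i-A_i}w\Big)+o_{\mathbb P}(1). \tag{5.2}
$$

By the definition of $\mathbb B_A$,
$$
\frac{A_i}n=\frac im-\frac{\mathbb B_A(A_i/n)}{\sqrt m},
$$
and likewise for $B$. Since $w\sim n\sqrt{2/m}$,
$$
\frac{B_i-A_i}w=(1+o(1))\,\frac{\mathbb B_A(A_i/n)-\mathbb B_B(B_i/n)}{\sqrt2}.
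$$
By Skorokhod's representation theorem we may assume that $\mathbb B_A$ and $\mathbb B_B$ converge uniformly to independent Brownian bridges. Their difference divided by $\sqrt2$ is again a standard bridge. So the sum in (5.2) is asymptotically a Riemann sum, and $W\Rightarrow\beta\,\mathbb B[g]$.

**Step 4: signal plus noise.** The variable $|A\cap S|$ is hypergeometric, with mean and variance at most $K$. So $|A\cap S|\le2K$ with probability tending to $1$.

On that event, apply (5.1) conditionally on $(A,B,S)$, with $I=[n]\setminus(A\cap S)$ and $J=[n]\setminus\varphi(A\cap S)$. It shows that the conditional law of $\xi_n(g)-W$ converges uniformly to $\mathcal N(0,\|g\|^2)$. Since $W$ is a function of $(A,B,S)$, the two terms are asymptotically independent. This proves the second assertion. ∎

## 6. Proofs of the main results

### Proof of Theorem 1(a)

Fix $\varepsilon>0$. The variable $\mathcal Z_\beta$ is a square-integrable function of $\xi$, and $C_c(\mathcal S)$ is dense in $L^2(\mathcal S)$. So there are $g_1,\dots,g_d\in C_c(\mathcal S)$ and a bounded continuous function $F$ such that
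$$
\mathbb E(\mathcal Z_\beta-F_\infty)^2<\varepsilon^2,\qquad\text{where } F_\infty=F(\xi(g_1),\dots,\xi(g_d)).
$$
Put $F_n=F(\xi_n(g_1),\dots,\xi_n(g_d))$.

The map $\xi_n$ is linear, so Proposition 8 holds jointly for $g_1,\dots,g_d$ by the Cramér–Wold device. Hence $F_n\Rightarrow F_\infty$ under $U$. Together with Lemma 5(b), it also gives
$$
\mathbb E_U[\tilde hF_n]=\mathbb E_QF_n\longrightarrow\mathbb E[\mathcal Z_\beta F_\infty].
$$
Proposition 7 and Lemma 5(a) give $\mathbb E_U\tilde h^2\to\mathbb E\mathcal Z_\beta^2$. Expanding the square,
$$
\mathbb E_U(\tilde h-F_n)^2\longrightarrow\mathbb E(\mathcal Z_\beta-F_\infty)^2<\varepsilon^2 .
$$
Also $\mathbb E_U(h-\tilde h)^2\to0$. So every bounded $1$-Lipschitz function $\psi$ satisfies
$$
\limsup_n|\mathbb E_U\psi(h)-\mathbb E\psi(\mathcal Z_\beta)|\le2\varepsilon .
$$
Thus $h\Rightarrow\mathcal Z_\beta$. The second moments converge by Proposition 7. ∎

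### Proof of Theorem 1(b)

By compactness and Lemma 5(c), it suffices to take a sequence with $\beta_n=\beta(\mathbf m)\to\beta\in[0,\infty]$ and show that the distance converges to $\Psi(\beta)$.

*Case $0<\beta<\infty$.* The densities $h$ are bounded in $L^2$, hence uniformly integrable. By part (a),
$$
\|P_{\mathbf m}-U\|_{TV}=\tfrac12\mathbb E_U|h-1|\to\Psi(\beta).
$$

*Case $\beta=0$.* For $\mathbb E_Uh^2$, the bound (4.6) used only (E1), so it holds for every schedule. If $v\le1$, then $np^2\le\sqrt2\,\beta_n^2$. If $v>1$, then $p<1/n$ by (4.1). In both cases $np^2\to0$. So (4.6) gives $\mathbb E_U(h-1)^2\to0$.

*Case $\beta=\infty$.* Fix $\beta_0\in(0,\infty)$. Appending a step $\nu_{n-1}$ to a schedule multiplies $p$ by $1-1/n$ and adds $1/(n(n-1))$ to $v$. Append such steps until the parameter first drops to $\beta_0$ or below, and call the resulting schedule $\mathbf m'$.

By (4.2), $nv\to\infty$ for $\mathbf m'$. So the last step changed the parameter by a factor $1+o(1)$, and $\beta(\mathbf m')\to\beta_0$. Convolution cannot increase the distance to $U$. By the first case,
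$$
\liminf\|P_{\mathbf m}-U\|_{TV}\ge\lim\|P_{\mathbf m'}-U\|_{TV}=\Psi(\beta_0).
$$
Now let $\beta_0\to\infty$. ∎

### Proofs of the corollaries

For $t$ repetitions of $\nu_m$, with $\gamma=\log(n/m)$,
$$
\beta^4=\frac{n^3e^{-4\gamma t}}{2t(e^\gamma-1)}=\frac{m^{4t+1}}{2t\,n^{4t-2}\,(1-m/n)}. \tag{6.1}
$$

*Corollary 2.* Here $\gamma=1/n+O(n^{-2})$. So $e^{-4\gamma t}\sim e^{-4c}n^{-3}\log n$ and $2t(e^\gamma-1)\sim\frac32\log n$. Thus $\beta^4\to\frac23e^{-4c}$, and Theorem 1(b) applies.

*Corollary 3.* In part (a), $0\le\log\frac{e^\gamma-1}\gamma\le\gamma=o(\log n)$, so $\gamma t_*\sim\frac34\log n$. Formula (6.1) becomes
$$
\beta^4=\frac{\log n}{2\gamma t}\,e^{-4\gamma(t-t_*)}.
$$
Along any sequence with $\gamma(t-t_*)\to c\in[-\infty,\infty]$, this converges to $\frac23e^{-4c}$. Theorem 1(b) and Lemma 5(c) now give the uniform statement.

Part (b) follows from the second expression in (6.1). In particular, $\beta\to0$ when $m\le n^{1-\varepsilon}$ and $t=\lceil1/\varepsilon\rceil$.

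*Corollary 4.* Take $t=1$, so that $h=Z_{n,m}/\mathbb E_UZ_{n,m}$ and $\beta^4=m^5/(2n^2(1-m/n))$.

- If $m=o(n^{2/5})$, then $\mathbb E_U|h-1|\to0$ by Theorem 1(b).
- If $m\sim\kappa n^{2/5}$, then Theorem 1(a) applies. The limit is nonconstant because $M(\beta)>1$.
- If $m/n^{2/5}\to\infty$, then $\mathbb E_U\min(h,1)=1-\|\nu_m-U\|_{TV}\to0$. So $h\to0$ in probability.

Passing to subsequences gives the "if and only if" statement. ∎

## References

[ACQ] G. Amir, I. Corwin, J. Quastel, Probability distribution of the free energy of the continuum directed random polymer in 1+1 dimensions, *Comm. Pure Appl. Math.* 64 (2011).

[AKQ] T. Alberts, K. Khanin, J. Quastel, The continuum directed random polymer, *J. Stat. Phys.* 154 (2014).

[BCGS] S. Brauner, P. Commins, D. Grinberg, F. Saliola, The $q$-deformed random-to-random family in the Hecke algebra, arXiv:2503.17580.

[Bi] P. Billingsley, *Convergence of Probability Measures*, first edition, Wiley, 1968.

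[BN] M. Bernstein, E. Nestoridi, Cutoff for random to random card shuffle, *Ann. Probab.* 47 (2019).

[DS] A. B. Dieker, F. V. Saliola, Spectral analysis of random-to-random Markov chains, *Adv. Math.* 323 (2018); arXiv:1509.08580.

[Ho] W. Hoeffding, A combinatorial central limit theorem, *Ann. Math. Statist.* 22 (1951).

[JS] V. Jain, M. Sawhney, Hitting time mixing for the random transposition walk, arXiv preprint, 2024.

[La] N. Lafrenière, Eigenvalues of symmetrized shuffling operators, arXiv:1811.07196.

[Ne] E. Nestoridi, The limit profile of star transpositions, arXiv:2111.03622.

[P1] R. G. Pinsky, Law of large numbers for increasing subsequences of random permutations, *Random Structures Algorithms* 29 (2006); arXiv:math/0407353.

[P2] R. G. Pinsky, When the law of large numbers fails for increasing subsequences of random permutations, *Ann. Probab.* 35 (2007); arXiv:math/0604067.

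[QRV] J. Quastel, A. Ramírez, B. Virág, KPZ fluctuations in the planar stochastic heat equation, arXiv preprint, 2022.

[RSW] V. Reiner, F. Saliola, V. Welker, Spectra of symmetrized shuffling operators, *Mem. Amer. Math. Soc.* 228 (2014).

[Sh] A. Shamov, On Gaussian multiplicative chaos, *J. Funct. Anal.* 270 (2016).

[SS] T. Sasamoto, H. Spohn, Exact height distributions for the KPZ equation with narrow wedge initial condition, *Nuclear Phys. B* 834 (2010).

[Su] E. Subag, A lower bound for the mixing time of the random-to-random insertions shuffle, *Electron. J. Probab.* 18 (2013).

[Te] L. Teyssier, Limit profile for random transpositions, *Ann. Probab.* 48 (2020).
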